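# Cluster realisations of all ıquantum groups of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed the universal ıquantum group of every Satake diagram of finite type into a quantum cluster algebra of the smallest possible rank. We prove an analogue of Feigin's conjecture: the embedding becomes birational after a finite Galois extension of the centre, whose Galois group is a Weyl group. The image consists exactly of the Weyl-invariant elements of the cluster algebra.

## 1. Introduction

Feigin's map embeds the positive part of a quantum group into a quantum torus with the same skew field of fractions [IM, Jo, Be]. Lu, Ruan and Zhang [LRZ] constructed homomorphisms from split ıquantum groups to quantum tori, as a first step towards cluster realisations of these algebras. To my knowledge, cluster realisations were previously known in two cases.

* **Quantum groups.** Realisations are due to Schrader–Shapiro [SS], Ip [Ip] and Goncharov–Shen [GS]. Goncharov and Shen conjectured that the image consists of the Weyl invariants. Shen [Sh] proved this in simply-laced types.
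* **Type AI.** Song [So] constructed a realisation and left open both its image and the other types. Choi [Ch] determined the image in the classical limit, for type $\mathrm{AI}_n$ with $n$ odd.

We construct a realisation and determine its image for every Satake diagram of finite type.

### Notation

The ground field is $\Bbbk=\mathbb Q(q^{1/2})$. Fix a finite root system with simple roots $\alpha_i$ $(i\in I)$, root lattice $Q$, Weyl group $W$, longest element $w_0$ and Weyl vector $\rho$. Put $d_i=(\alpha_i,\alpha_i)/2$, $q_i=q^{d_i}$, $\alpha_i^\vee=\alpha_i/d_i$ and $\alpha_{i^*}=-w_0\alpha_i$.

The Drinfeld double $\mathbf U$ has generators $E_i,F_i$ of degrees $|E_i|=\alpha_i=-|F_i|$ and commuting invertible generators $K_i,K_i'$. They satisfy the quantum Serre relations and
$$K_ixK_i^{-1}=q^{(\alpha_i,|x|)}x=K_i'^{-1}xK_i',\qquad [E_i,F_j]=\delta_{ij}\frac{K_i-K_i'}{q_i-q_i^{-1}}.$$
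The $K_i,K_i'$ are group-like, $\Delta E_i=E_i\otimes1+K_i\otimes E_i$, and $\Delta F_i=F_i\otimes K_i'+1\otimes F_i$.

Let $(J,\tau)$ be a Satake diagram, with black nodes $J\subset I$ and diagram involution $\tau$. Let $Q_J$ and $w_J$ be the root lattice and longest element for $J$, so that $\tau=-w_J$ on $Q_J$. For $i\notin J$ put $\Theta_i=T_{w_J}(E_i)$, using Lusztig's symmetries $T''_{j,1}$. The universal ıquantum group $\mathbf U^\imath$ [WZ] is the right coideal subalgebra generated by
$$B_i=F_i+\Theta_{\tau i}K_i'\quad(i\notin J),\qquad B_j=F_j,\ \ E_j\quad(j\in J),$$
and the group $\Gamma=\{K_\mu K'_{\mu'}:\mu-\tau\mu'\in Q_J\}$. Letzter's coideal subalgebras arise from it by central reduction.

Let $\sigma$ be the diagram involution $-w_0\tau$, and let $W^\sigma\subset W$ be its fixed subgroup.

### Results

In §4 we attach a seed to reduced words for $w_0$ and $w_J$. Its rank is
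$$\ell(w_0)+\ell(w_J)+|I|+|J|=\operatorname{GKdim}\mathbf U^\imath .$$
Let $\mathcal T$ be its quantum torus and $\mathcal F=\operatorname{Frac}\mathcal T$. Let $\mathcal L\subset\mathcal T$ be the quantum cluster algebra in the sense of [GS, So]: the elements that remain Laurent under every sequence of mutations. We write $Z(\cdot)$ for centres.

**Theorem A.** *There is an explicit injective algebra homomorphism $\varphi:\mathbf U^\imath\to\mathcal L$. It sends the elements of $\Gamma$ to scalar multiples of monomials.*

**Theorem B.** *Let $\mathcal F_0=\operatorname{Frac}\varphi(\mathbf U^\imath)$, and let $\mathcal W$ be the group of automorphisms of $\mathcal F$ that fix $\mathcal F_0$ pointwise.*

1. *$Z(\mathcal F)$ is a finite extension of $Z(\mathcal F_0)$, and $\mathcal F=\mathcal F_0\otimes_{Z(\mathcal F_0)}Z(\mathcal F)$.*
2. *$\mathcal W\cong W^\sigma$ and $\mathcal F_0=\mathcal F^{\mathcal W}$.*
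3. *$\varphi(\mathbf U^\imath)=\mathcal L\cap\mathcal F^{\mathcal W}$.*

For $J=I$ we have $\mathbf U^\imath=\mathbf U$. Part (3) then gives, over $\Bbbk$ and for the realisation constructed here, the statement conjectured by Goncharov and Shen, including the non-simply-laced types. We do not treat integral forms, braid symmetries or the dependence on the reduced words, and we do not assert that $\mathcal W$ preserves $\mathcal L$.

Several ideas come from earlier work. Potentials and their amalgamation are from [SS, Ip, GS], and gluing a quiver to itself is from [CS, So]. The contraction in §4 is related to the use of Heisenberg doubles in [KY]. Screening operators and the dominant-monomial method come from the theory of $q$-characters [FR, FM, He]. The module in §6 is modelled on [JL].

## 2. Preliminaries

### Quantum tori

Let $M$ be a lattice with a skew form $\langle\,,\rangle$ valued in $\frac12\mathbb Z$. The quantum torus $\mathcal T(M)$ has basis $X^u$ $(u\in M)$ and product $X^uX^v=q^{\langle u,v\rangle}X^{u+v}$. The *exponents* of an element are the vectors that occur in it. The centre is spanned by the $X^u$ with $u$ in the radical of the form, and its fraction field is the centre of $\operatorname{Frac}\mathcal T(M)$. Subalgebras have finite Gelfand–Kirillov dimension, so they are Ore domains.

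A translation-invariant total order on $M$ embeds $\operatorname{Frac}\mathcal T(M)$ into Malcev–Neumann series. Every nonzero element then has a largest exponent, called its leading exponent.

**Lemma 1.** *Let $M'\subset M$ be a sublattice and $A\subset\mathcal T(M')$ a subalgebra with $\operatorname{GKdim}A=\operatorname{rank}M'$. If $y\in\operatorname{Frac}\mathcal T(M)$ commutes with $A$, then every exponent of $y$ is orthogonal to $M'$.*

*Proof.* For a finite-dimensional $V\subset A$, the dimension of $V^n$ equals the number of its leading exponents, and these lie in a ball of radius $O(n)$. Hence the leading exponents of $A$ span $M'\otimes\mathbb Q$. Delete from $y$ all terms orthogonal to $M'$. The remainder still commutes with $A$. If it were nonzero, its leading exponent would be orthogonal to all leading exponents of $A$, a contradiction. ∎

### Seeds

A seed [FG] is such a lattice $\Lambda$ with a basis. Some basis vectors $\varepsilon_k$ are *mutable*. They carry positive integers $d_k$ such that $n_k(u)=\langle\varepsilon_k,u\rangle/d_k$ is integral on $\Lambda$. The other basis vectors are *frozen*.

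Mutation at $k$ replaces $\mathcal T(\Lambda)$ by its image under the automorphism of the skew field given by
$$X^u\longmapsto X^u\prod_{s=1}^{n_k(u)}\bigl(1+q^{d_k(2s-1)}X^{\varepsilon_k}\bigr)\qquad(n_k(u)\ge0).$$
So $f\in\mathcal T(\Lambda)$ stays Laurent exactly when the following condition holds.

> $(L_k)$ Whenever $n_k(u)>0$, the part of $f$ supported on $u+\mathbb Z\varepsilon_k$ equals the displayed product times a Laurent polynomial in $X^{\varepsilon_k}$.

For $n_k(u)=1$ the product is $X^u+X^{u+\varepsilon_k}$. The elements satisfying $(L_k)$ form a subalgebra.

An element is universally Laurent if and only if it satisfies every $(L_k)$. This is the quantum upper bound theorem [BZ, Theorem 5.1]. To apply that theorem, adjoin vectors $v_k$ with $n_l(v_k)=-\delta_{kl}$. Together with a basis of $\bigcap\ker n_k$ they form a quantum seed in the sense of [BZ], whose mutated tori meet $\operatorname{Frac}\mathcal T(\Lambda)$ in ours.

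### Facts about quantum groups

Define $\partial_j$ on $\mathbf U^+$, and on the free algebra on the $E_i$, by $\partial_jE_i=\delta_{ij}$ and
$$\partial_j(xy)=x\,\partial_j(y)+q^{(\alpha_j,|y|)}\partial_j(x)\,y.$$
Put $\operatorname{ad}(E_j)x=E_jx-q^{(\alpha_j,|x|)}xE_j$. We use the following results.

* **(F1)** A homogeneous element of $\mathbf U^+$ of nonzero degree that is killed by all $\partial_j$ is zero [Lu, 1.2.15].
* **(F2)** Let $(i_1,\dots,i_N)$ be a reduced word for $w_0$, and let $x_lx_k=q^{(\alpha_{i_k},\alpha_{i_l})}x_kx_l$ for $k<l$. Then $\Phi(E_i)=\sum_{i_k=i}x_k$ defines an embedding of $\mathbf U^+$ that induces an isomorphism of skew fields [Jo, Be].
* **(F3)** $\mathbf U^+$ has a nonzero central element $D$ of degree $2\rho$, a quantum minor [Ca].
* **(F4)** $\Theta_i$ is a nonzero multiple of some $\operatorname{ad}(E_{j_1})\cdots\operatorname{ad}(E_{j_r})E_i$ with all $j_t\in J$. It has degree $w_J\alpha_i$ and is killed by $\operatorname{ad}(E_j)$ for $j\in J$ [Ko, Lemma 3.5].
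* **(F5)** Let $F_{i_1}\cdots F_{i_r}$ and $E_{j_1}\cdots E_{j_s}$ run over monomial bases of $\mathbf U^-$ and $\mathbf U_J^+$, and let $k\in\Gamma$. The products $B_{i_1}\cdots B_{i_r}E_{j_1}\cdots E_{j_s}k$ form a basis of $\mathbf U^\imath$. See [Ko, Proposition 6.2], and [LYZ, §2.4] for the universal version.

## 3. Potentials of a word

Let $\mathbf w=(i_1,\dots,i_N)$ be a word. Call $i_k$ the *colour* of the position $k$, and put $d_k=d_{i_k}$. Let $M_{\mathbf w}=Q\oplus\mathbb Z^N\oplus Q$, and let $\xi_k$ be the standard basis of $\mathbb Z^N$.

Picture $u=(\beta,\sum u_k\xi_k,\lambda)$ as weights placed on a line: $\beta$ at the left end, $u_k\alpha_{i_k}$ at position $k$, and $\lambda$ at the right end. The *position form* is the skew form that pairs a weight $\mu$ with a weight $\mu'$ placed to its right to $-\frac12(\mu,\mu')$. Weights at the same place pair to zero.

Call $u$ *neutral* if its total weight is zero. Its *charges* are then
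$$c_k(u)=u_k+(\alpha_{i_k}^\vee,\operatorname{wt}_{>k}u)=-u_k-(\alpha_{i_k}^\vee,\operatorname{wt}_{<k}u),$$
where $\operatorname{wt}_{>k}$ and $\operatorname{wt}_{<k}$ are the total weights to the right and to the left of $k$. By triangularity, a neutral vector is determined by its charges and either end weight, and these can be prescribed freely.

For neutral $u$ and arbitrary $v$, the definitions give
$$\langle u,v\rangle=\sum_kd_kc_k(u)v_k-\tfrac12(\beta(u),\beta(v))+\tfrac12(\lambda(u),\lambda(v)).\tag{3.1}$$
Since $\operatorname{wt}_{\ge k}u=s_{i_k}(\operatorname{wt}_{>k}u)+c_k\alpha_{i_k}$, we also have
$$\beta+s_{i_1}\cdots s_{i_N}\lambda+\sum_kc_k\theta_k=0,\qquad\text{where }\theta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}.\tag{3.2}$$

Put $x_k=X^{\xi_k}$ and $p_j=\sum_{i_k=j}x_k$. The *screening operator* $S_jy=[y,p_j]/(q_j-q_j^{-1})$ is a derivation. For neutral $u$,
$$S_jX^u=\sum_{i_k=j}[c_k(u)]_{q_j}\,X^{u+\xi_k}.\tag{3.3}$$

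A neutral vector is *left* if $\lambda=0$, and *right* if $\beta=0$.

* A *left $i$-potential* is an element $y$ whose exponents are left vectors with $\beta=\alpha_i$, such that $S_jy=-\delta_{ij}X^{(\alpha_i,0,0)}$ for all $j$.
* A *right $i$-potential* is an element $y$ whose exponents are right vectors with $\lambda=\alpha_i$, such that $S_jy=\delta_{ij}X^{(0,0,\alpha_i)}$ for all $j$.

Reversing the word gives an anti-isomorphism of tori that exchanges the two notions.

**Proposition 2.** *Let $\mathbf w$ be a reduced word for $w_0$.*

*(a) There are left and right $i$-potentials $\ell_i$ and $r_i$.*

*(b) Each of $E_i\mapsto\ell_i$ and $E_i\mapsto r_i$ defines an embedding of $\mathbf U^+$.*

*(c) $[\ell_i,r_j]=0$ unless $i=j^*$. The commutator $[\ell_{j^*},r_j]$ is a nonzero multiple of the neutral monomial with zero charges and $\lambda=\alpha_j$.*

*(d) The $\ell_i$ generate the skew field of the torus of left vectors.*

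*Proof.* (a) By Lemma 1, an exponent $a\in\mathbb Z^N$ of $\Phi(D)$ is orthogonal to every $\xi_k$. So all charges of the left vector $(-2\rho,a,0)$ equal $1$, and $\Phi(D)$ is a multiple of a single monomial. Applying $\partial_i$ to $DE_j=E_jD$ gives
$$E_j\,\partial_i(D)-q^{(\alpha_i,\alpha_j)}\partial_i(D)\,E_j=\delta_{ij}(1-q_i^2)D.$$
Hence
$$r_i=q_i^{-1}\,\Phi(\partial_iD)\,\Phi(D)^{-1}X^{(0,0,\alpha_i)}$$
is a right $i$-potential. The reversed word yields $\ell_i$.

(b) For homogeneous $x$ in the free algebra, (3.1) gives
$$S_j\bigl(x(\ell)\bigr)=-(\partial_jx)(\ell)\,X^{(\alpha_j,0,0)}.\tag{3.4}$$
By Lemma 1 and (3.1), a combination of neutral monomials killed by all $S_j$ has zero charges. The only left vector with zero charges is $0$. Thus, in nonzero degree, $x(\ell)=0$ if and only if all $(\partial_jx)(\ell)$ vanish. By induction and (F1), this holds exactly when $x=0$ in $\mathbf U^+$. The statement for $r_i$ follows by reversal.

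(c) By (3.1), $S_l\ell_i$ commutes with $r_j$, and $S_lr_j$ commutes with $\ell_i$. So all $S_l$ kill $[\ell_i,r_j]$, and its exponents have zero charges. They also have $\beta=\alpha_i$ and $\lambda=\alpha_j$, which forces $i=j^*$ by (3.2).

If $[\ell_{j^*},r_j]$ vanished too, then $r_j$ would commute with all $\ell_i$. By Lemma 1 its exponents would be orthogonal to all left vectors, and so would have zero charges by (3.1). This is impossible for a nonzero right vector.

(d) The exponents of $D(\ell)$ have $\beta=2\rho$ and are orthogonal to all left vectors. By (3.1) all their charges equal $-1$. So $D(\ell)$ is a nonzero multiple of a monomial, and $S_j(D(\ell))$ is a nonzero multiple of $D(\ell)p_j$. By (3.4), the skew field generated by the $\ell_i$ contains every $p_jX^{(-\alpha_j,0,0)}$. Up to scalars, these are the images of the $p_j$ under the isomorphism $X^a\mapsto X^{(-\operatorname{wt}a,a,0)}$ from $\mathcal T(\mathbb Z^N)$ onto the torus of left vectors. Now apply (F2). ∎

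## 4. The seed and the embedding

### The seed

Choose reduced words $\mathbf a$ for $w_0$ and $\mathbf b$ for $w_J$, and write $\mathbf{ab}=(i_1,\dots,i_m)$.

We make one assumption on $\mathbf a$. The involution $\sigma$ exchanges two adjacent nodes only in a component of type $\mathrm{AI}_{2r}$. There we require these two letters to alternate in $\mathbf a$, with an odd total number of occurrences. The word $(1,\dots,2r)(1,\dots,2r-1)\cdots(1)$ has this property.

Insert a new place, carrying a weight $\gamma\in Q$, between $\mathbf a$ and $\mathbf b$. Vectors are now $u=(\beta,a,\gamma,a',\lambda)$. Define the position form $\langle\,,\rangle_0$, neutrality and charges as before. For neutral $u$,
$$\langle u,v\rangle_0=\sum_kd_kc_k(u)v_k-\tfrac12(\beta(u),\beta(v))+\tfrac12(\varpi(u),\gamma(v))+\tfrac12(\lambda(u),\lambda(v)),\tag{4.1}$$
where $\varpi(u)=(\operatorname{wt}a'+\lambda)-(\beta+\operatorname{wt}a)$. Twist this form by setting
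$$\langle u,v\rangle=\langle u,v\rangle_0+\tfrac12\Omega(u,v)-\tfrac12\Omega(v,u),\qquad\Omega(u,v)=\bigl(\lambda(u),\ \sigma\beta(v)-(\tau+w_J)\gamma(v)\bigr).$$
Note that $\tau+w_J$ is self-adjoint and kills $Q_J$.

Let $\widehat\Lambda$ be the lattice of neutral vectors with the form $\langle\,,\rangle$. Put
$$\Lambda=\{u\in\widehat\Lambda:\gamma(u)\in Q_J\},\qquad\mathcal T=\mathcal T(\Lambda).$$
The lattices $M_{\mathbf a}$, $M_{\mathbf b}$, $M_{\mathbf{ab}}$ sit in this picture with end weights $(\beta,\gamma)$, $(\gamma,\lambda)$, $(\beta,\lambda)$ respectively. A neutral vector of one of these words has zero charges outside that word. Let $\Lambda_{\mathbf a},\Lambda_{\mathbf b}\subset\Lambda$ be the lattices of left vectors of $\mathbf a$ and $\mathbf b$.

For $1\le k\le m$, let $k^+$ be the next position of colour $i_k$, and put $\varepsilon_k=\xi_{k^+}-\xi_k$. If there is no such position, let $k^+$ be the first position of colour $\sigma(i_k)$. In that case let $\varepsilon_k$ be $\xi_{k^+}-\xi_k$ with end weights $\beta=-\sigma\alpha_{i_k}$ and $\lambda=\alpha_{i_k}$. The contribution of these end weights to (4.1) cancels against the $\Omega$-terms, so
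$$n_k(u)=c_k(u)-c_{k^+}(u)\qquad(u\in\Lambda).\tag{4.2}$$

The $\varepsilon_k$ are our mutable vectors. The frozen vectors are the vectors in $\Lambda_{\mathbf a}$ or $\Lambda_{\mathbf b}$ whose only nonzero charge is $c_k=-1$, at a position $k$ whose root $\theta_k$, computed in that word, is simple.

Together these form a basis of $\Lambda$. Indeed, the $\varepsilon_k$ of the first kind form a basis of the kernel of $u\mapsto(\beta,\gamma,\lambda)$. By (3.2), the remaining vectors map to a basis of $Q\oplus Q_J\oplus Q$.

For $\mu\in Q$, let $\kappa_\mu,\kappa'_\mu\in\widehat\Lambda$ be the vectors with zero charges for which $(\beta,\gamma,\lambda)$ equals $(-w_0\mu,\mu,0)$ and $(0,-w_J\tau\mu,\tau\mu)$ respectively. Define the degree $|v|=w_0\beta+\gamma+w_J\lambda$. Substitution in (4.1) and $\Omega$ gives
$$\langle\kappa_\mu,v\rangle=\tfrac12(\mu,|v|)=-\langle\kappa'_\mu,v\rangle,\qquad|\kappa_\mu|=|\kappa'_\mu|=0.\tag{4.3}$$
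The charge map $c$ sends $\Lambda_{\mathbf a}\oplus\Lambda_{\mathbf b}$ bijectively to $\mathbb Z^m$. Therefore
$$\Lambda=\Lambda_{\mathbf a}\oplus\Lambda_{\mathbf b}\oplus\Lambda_0,\qquad\Lambda_0=\{\kappa_\mu+\kappa'_{\mu'}:\mu-\tau\mu'\in Q_J\}.\tag{4.4}$$

### A contraction of the Drinfeld double

Let $\mathbf H_s$ be the $\Bbbk[s]$-algebra with the presentation of $\mathbf U$, except that $K_i-K_i'$ is replaced by $K_i-s^2K_i'$ for $i\notin J$. Put $\mathbf H=\mathbf H_s/(s)$. Rescaling
$$E_i\mapsto s^{-1}E_i,\qquad K_i\mapsto s^{-1}K_i,\qquad K_i'\mapsto sK_i'\qquad(i\notin J),$$
and fixing the other generators, defines an isomorphism $\psi:\mathbf U[s^{\pm1}]\to\mathbf H_s[s^{-1}]$. The usual triangular basis of $\mathbf U$ spans $\mathbf H_s$ and is independent after inverting $s$. So $\mathbf H_s$ is free over $\Bbbk[s]$.

Under $\psi$ the powers of $s$ cancel in every generator of $\mathbf U^\imath$. Setting $s=0$ gives a homomorphism $\mathbf U^\imath\to\mathbf H$, which sends each generator to the element with the same formula.

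### The homomorphism

Apply Proposition 2 to $\mathbf a$, and to $\mathbf b$ with the root system $J$. For $i\in I$ and $j\in J$, let

* $f_i$ be the left $i^*$-potential and $e_i$ the right $i$-potential of $\mathbf a$;
* $e_j'$ be the left $j$-potential and $f_j'$ the right $\tau j$-potential of $\mathbf b$.

Put $e_i'=f_i'=0$ for $i\notin J$. The form $\Omega$ vanishes within each of the two families, so Proposition 2 remains valid in $\mathcal T(\widehat\Lambda)$. The elements $e_i,e_i'$ have degree $\alpha_i$, and $f_i,f_i'$ have degree $-\alpha_i$. From (4.1) and $\Omega$ we get
$$e_ie_j'=q^{(\alpha_i,\alpha_j)}e_j'e_i,\qquad f_if_j'=q^{-(\alpha_i,\alpha_j)}f_j'f_i,\qquad[f_i,e_j']=[e_i,f_j']=0.\tag{4.5}$$

Define
$$\varphi(E_i)=e_i+e_i',\qquad\varphi(F_i)=f_i+f_i',$$
$$\varphi(K_i)=(q_i-q_i^{-1})[e_i,f_i],\qquad\varphi(K_j')=-(q_j-q_j^{-1})[e_j',f_j']\quad(j\in J).$$
By Proposition 2(c), the last two are nonzero multiples of $X^{\kappa_{\alpha_i}}$ and $X^{\kappa'_{\alpha_j}}$. For $i\notin J$, let $\varphi(K_i')$ be a nonzero multiple of $X^{\kappa'_{\alpha_i}}$, with the scalar chosen below.

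This defines a homomorphism $\varphi:\mathbf H\to\mathcal T(\widehat\Lambda)$. The Cartan relations are (4.3). The relations for $[E_i,F_j]$ follow from (4.5) and Proposition 2(c). The Serre relations follow from Proposition 2(b), (4.5) and the braided coproduct of $\mathbf U^+$. We also write $\varphi$ for the composite map on $\mathbf U^\imath$.

**Proposition 3.** *For $i\notin J$, the element $\varphi(\Theta_i)X^{\kappa'_{\tau\alpha_i}}$ is a nonzero multiple of a right $i$-potential $g_i$ of the word $\mathbf{ab}$.*

*Proof.* Work first with all vectors having $\beta=\lambda=0$, neutral or not. There $\Omega=0$ and the degree is $\gamma$. Let $h_i$ be the monomial with $\gamma=\alpha_i$ and all other coordinates zero. The screening operators of $\mathbf{ab}$ satisfy $S_le_i=\delta_{li}h_i$ and $S_le_j'=-\delta_{lj}h_j$. So they kill $\varphi(E_j)$ for $j\in J$.

By (F4), $S_l\varphi(\Theta_i)=\delta_{li}\,y$, where $y$ is obtained from $h_i$ by the operators $\operatorname{ad}\varphi(E_j)$ that produce $\Theta_i$ from $E_i$. Also $\operatorname{ad}\varphi(E_j)\,y=0$ for $j\in J$.

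By (4.1), $e_jx=q^{(\alpha_j,|x|)}xe_j$ for every monomial $x$ with $a=0$. So in both statements we may replace $\varphi(E_j)$ by $e_j'$. Since $h_ie_j'=q^{(\alpha_i,\alpha_j)}e_j'h_i$, we obtain
$$y=(\partial_i\Theta_i)(e')\,h_i,\qquad e_j'y=q^{(\alpha_j,w_J\alpha_i)}ye_j'.$$
The operators $\operatorname{ad}(E_j)$ preserve each $\ker\partial_l$, so $\partial_l\Theta_i=0$ for $l\ne i$. Hence $y\neq0$, by (F1) and Proposition 2(b).

Let $v=(0,0,0,0,\alpha_i)-\kappa'_{\tau\alpha_i}$. By (4.1), $X^v$ has the same commutation relations with the $e_j'$ as $y$. Thus $yX^{-v}$ commutes with all $e_j'$. Its exponents lie in $\Lambda_{\mathbf b}$ and have $\gamma=0$. By Lemma 1 and (3.1) they have zero charges, so they are zero. Hence $y$ is a nonzero multiple of $X^v$.

By (4.3), multiplying $\varphi(\Theta_i)$ by $X^{\kappa'_{\tau\alpha_i}}$ translates its exponents, up to one overall scalar. The translated exponents are right vectors of $\mathbf{ab}$ with $\lambda=\alpha_i$. The translation preserves charges, so it commutes with formula (3.3), and it sends $v$ to $(0,0,0,0,\alpha_i)$. ∎

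Choose the scalars so that $\varphi(\Theta_{\tau i}K_i')=g_{\tau i}$. For $j\in J$ put $g_{\tau j}=f_j'$. Then
$$\boxed{\ \varphi(B_i)=f_i+g_{\tau i}\quad(i\in I),\qquad\varphi(E_j)=e_j+e_j'\quad(j\in J).\ }$$
Here $f_i$ and $g_{\tau i}$ are a left $i^*$-potential and a right $\tau i$-potential of $\mathbf{ab}$. Up to scalars, $\varphi$ identifies $\Gamma$ with $\Lambda_0$. In particular $\varphi(\mathbf U^\imath)\subset\mathcal T$.

*Example.* In type $\mathrm{AI}_1$, with frozen vector $u$, we get
$$\varphi(B)=X^u+X^{u+\varepsilon},\qquad\varphi(KK')=-q^{-1}(q-q^{-1})^2X^{2u+\varepsilon}.$$
Setting $X^{2u+\varepsilon}=1$ recovers the map $B\mapsto x+x^{-1}$ and the distinguished parameter of [LRZ].

### Injectivity

Fix an integer $M$ larger than the height of every root. Define a linear form $\eta$ on $\widehat\Lambda=\Lambda_{\mathbf a}\oplus\Lambda_{\mathbf b}\oplus\ker c$ to be $M\operatorname{ht}\beta$ on $\Lambda_{\mathbf a}$, to be $\operatorname{ht}\gamma$ on $\Lambda_{\mathbf b}$, and to vanish on $\ker c$.

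The elements $f_i,e_j',e_i,f_j'$ are $\eta$-homogeneous of degrees $M,1,-M,-1$. So the top components of $\varphi(B_i)$ and $\varphi(E_j)$ are $f_i$ and $e_j'$. The basis (F5) therefore maps to elements with top components
$$f_{i_1}\cdots f_{i_r}\,e'_{j_1}\cdots e'_{j_s}\,\varphi(k).\tag{4.6}$$
These are linearly independent by Proposition 2(b) and (4.4). Hence $\varphi$ is injective on $\mathbf U^\imath$.

For an order refining $\eta$, the leading exponents of $\varphi(\mathbf U^\imath)$ span $\Lambda\otimes\mathbb Q$. So $\operatorname{GKdim}\mathbf U^\imath=\operatorname{rank}\Lambda$.

## 5. The Laurent property

A *row* $R$ is the set of positions whose colours lie in one $\sigma$-orbit. The map $k\mapsto k^+$ permutes it cyclically. Write $c_R$ for the vector of charges in $R$, and $\mathbf 1_s$ for unit vectors. There are two types of rows, distinguished by a number $h$.

* **$h=1$.** The row has one colour or two orthogonal colours. Label it by $\mathbb Z/n$ so that $s^+=s+1$.
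* **$h=2$.** The row has two adjacent colours, which alternate. Label it $1,\dots,n$ from left to right, modulo $n$. Here $n\ge3$ is odd and $s^+=s+2$.

The definition of charge gives
$$c_R(\varepsilon_s)=\mathbf 1_s+\mathbf 1_{s+1}\quad(h=1),\qquad c_R(\varepsilon_s)=\mathbf 1_s-\mathbf 1_{s+1}+\mathbf 1_{s+2}\quad(h=2).\tag{5.1}$$

For $u\in\Lambda$ with $c_R(u)=-\mathbf 1_s$, define a *block at $s$* by
$$P_u=X^u+X^{u+\varepsilon_{s-1}}\quad(h=1),\qquad P_u=X^u+X^{u+\varepsilon_{s-2}}+X^{u+\varepsilon_{s-2}+\varepsilon_{s-3}}\quad(h=2).$$
Its terms have $R$-charges $-\mathbf 1_s,\ \mathbf 1_{s-1}$ in the first case, and $-\mathbf 1_s,\ \mathbf 1_{s-2}-\mathbf 1_{s-1},\ \mathbf 1_{s-3}$ in the second.

Let $\mathcal K_R\subset\mathcal T$ be the subalgebra generated by the blocks and the monomials with $c_R=0$. These monomials commute with all $X^{\varepsilon_s}$, $s\in R$. So they $q$-commute with blocks, and two blocks at $s$ differ by such a monomial factor, up to a scalar.

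Call $g\in\Lambda$ *$R$-negative* if $c_s(g)\le0$ for all $s\in R$. For such $g$, let $P_g$ be the product of $-c_s(g)$ blocks at $s$ for each $s$, in a fixed order, and a monomial with $c_R=0$, normalised so that
$$P_g=X^g+\text{terms above }g.$$
Here $u$ is *above* $g$ if $u-g$ is a nonempty sum of vectors $\varepsilon_s$, $s\in R$. Each $\varepsilon_s$ increases $\sum_{t\in R}c_t$. Thus only finitely many $R$-negative vectors lie above a given vector.

**Lemma 4.** *The $P_g$ form a basis of $\mathcal K_R$. Every element of $\mathcal K_R$ satisfies $(L_k)$ for $k\in R$.*

*Proof.* By (4.2) and the listed charges, the exponents of a block on which $n_k>0$ are either absent or form a single pair $v,v+\varepsilon_k$ with $n_k=1$. This proves the second assertion.

The $P_g$ are independent by triangularity. To show that they span, take blocks at $s\neq s'$, with exponents $u_0,u_1,\dots$ and $u_0',u_1',\dots$ in the order written above. Let $d$ be the common value of $d_k$ on $R$, and put
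$$m_{ab}=\bigl(\langle u_a,u_b'\rangle-\langle u_0,u_0'\rangle\bigr)/d.$$
A suitable $q$-commutator of the two blocks equals $\sum_{a,b}(q^{dm_{ab}}-q^{-dm_{ab}})X^{u_a+u_b'}$.

By (4.2), the matrix $m$ is a sum of contributions from the integers $p\equiv s'-s\pmod n$. The contribution of $-p$ is minus the transpose of that of $p$. The nonzero contributions for $p>0$ are as follows.

| $h$ | $p$ | nonzero entries | resulting term, up to a scalar |
|---|---|---|---|
| 1 | 1 | $m_{01}=1$ | a monomial with $c_R=0$ |
| 2 | 1 | $m_{11}=1,\ m_{02}=-1$ | zero, since $u_1+u_1'=u_0+u_2'$ |
| 2 | 2 | $m_{01}=m_{02}=m_{12}=1$ | a block at $s+1$ |
| 2 | 3 | $m_{02}=1$ | a monomial with $c_R=0$ |

Congruent values of $p$ contribute to disjoint sets of entries. So blocks can be reordered modulo products of fewer blocks, and the $P_g$ span. ∎

**Lemma 5.** *Let $y\ne0$ be a combination of neutral monomials of a word $\mathbf w$, with fixed end weights, and suppose $S_jy=0$. Let $k_1<\dots<k_r$ be the positions of colour $j$. Let $g$ be the lexicographically least exponent of $y$, comparing coordinates from right to left.*

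*(a) Every exponent of $y$ satisfies $c_{k_1}\ge0\ge c_{k_r}$.*

*(b) $c_{k_1}(g)=0$, and $c_{k_t}(g)\le0$ for all $t$.*

*(c) If $c_{k_2}(g)<0$, then $g+p(\xi_{k_2}-\xi_{k_1})$ is an exponent of $y$ for some $p>0$.*

*Proof.* The operator $S_j$ does not change coordinates of other colours, so we may assume that these are fixed. Then $c_{k_r}(u)-u_{k_r}$ is constant. The terms of $S_jy$ with the largest possible $k_r$-coordinate show that $c_{k_r}=0$ where $u_{k_r}$ is maximal. Hence $c_{k_r}\le0$ throughout. Symmetrically $c_{k_1}\ge0$, which proves (a).

The part of $y$ with smallest $u_{k_r}$ is killed by the sum (3.3) over $k_1,\dots,k_{r-1}$ alone. Repeating the argument gives $c_{k_t}(g)\le0$ for all $t$. At the step $t=2$, the exponent with largest $k_2$-coordinate has $c_{k_2}=0$, which gives (c). At the step $t=1$, neutrality leaves only the exponent $g$, so $c_{k_1}(g)=0$. ∎

**Proposition 6.** *$\varphi(\mathbf U^\imath)\subset\mathcal K_R$ for every row $R$.*

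*Proof.* Let $\mathbf w$ be $\mathbf a$, $\mathbf b$ or $\mathbf{ab}$. Suppose that $y$ is supported on $\Lambda\cap M_{\mathbf w}$, has fixed end weights, and is killed by $S_j$ for the colours $j$ of $R$. We claim that $y\in\mathcal K_R$.

Call a block *internal* if each $\varepsilon_k$ occurring in it has $k<k^+$, with both positions in $\mathbf w$. By (3.3), these $S_j$ kill internal blocks and monomials with $c_R=0$. They also kill products of such elements, because for fixed end weights $\Omega$ changes a product only by a scalar.

By Lemma 5(b), the least exponent $g$ of $y$ is $R$-negative and has charge zero at the first position of each colour of $R$ in $\mathbf w$. If $h=2$, then also $c_3(g)=0$. Otherwise Lemma 5(c) would give an exponent $g+p\varepsilon_1$ with $c_2=-p<0$, contrary to Lemma 5(a). So $P_g$ involves only internal blocks, and its factors can be chosen in $\Lambda\cap M_{\mathbf w}$.

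Subtracting a multiple of $P_g$ raises the least exponent. The process stops, since only finitely many $R$-negative vectors lie above the exponents of $y$. This proves the claim.

In particular, $j$-potentials lie in $\mathcal K_R$ when $j$ is not a colour of $R$. When $j$ is a colour of $R$, we may replace a $j$-potential, modulo $\mathcal K_R$, by any element satisfying its defining conditions for the colours of $R$ alone.

For $h=1$, use $X^{(\alpha_j,-\xi_k,0)}$ for a left potential, with $k$ the first position of colour $j$ in $\mathbf w$. Use its mirror image for a right potential. Then $\varphi(B_i)$ becomes a block $X^u+X^{u+\varepsilon_k}$, with $k$ the last position of colour $\tau i$ in $\mathbf{ab}$. Likewise $\varphi(E_j)$ becomes such a block, with $k$ the last position of colour $j$ in $\mathbf a$.

For $h=2$ the colours are white. Let $\alpha,\alpha'$ be the simple roots at the positions $1,2$ of $R$. For the two left potentials use
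$$X^{(\alpha,-\xi_1,0)}\qquad\text{and}\qquad X^{(\alpha',\,\xi_1-\xi_2-\xi_3,\,0)}+X^{(\alpha',-\xi_2,0)},$$
and use their mirror images for the right potentials. The two elements $\varphi(B_i)$ concerned become blocks at $1$ and at $3$.

Finally, the elements of $\varphi(\Gamma)$ have zero charges. ∎

By Lemma 4 and Proposition 6, $\varphi(\mathbf U^\imath)$ satisfies every $(L_k)$, so it lies in $\mathcal L$. **This proves Theorem A.**

## 6. The skew field of fractions

We prove Theorem B(1). Fix a total order on $\Lambda$ refining $\eta$.

### Central elements

Lemma 1 gives $Z(\mathcal F_0)\subset Z(\mathcal F)$. A central monomial $z$ is algebraic over $\mathcal F_0$, since otherwise $\varphi(\mathbf U^\imath)[z]$ would have GK dimension greater than $\operatorname{rank}\Lambda$. Its monic minimal polynomial is invariant under conjugation, so has coefficients in $Z(\mathcal F_0)$. Hence $Z(\mathcal F)$ is finite over $Z(\mathcal F_0)$.

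The ring $\mathcal F'=\mathcal F_0\otimes_{Z(\mathcal F_0)}Z(\mathcal F)$ is simple, so it embeds in $\mathcal F$. It is then a domain of finite dimension over $\mathcal F_0$, hence a skew field. We must show that $\mathcal F'=\mathcal F$.

Let $\zeta\in\Lambda_{\mathbf a}\oplus\Lambda_{\mathbf b}$ have all charges equal to $-1$. By (3.2) it has $\beta=2\rho$, $\gamma=2\rho_J$ and $\lambda=0$, where $\rho_J$ is the Weyl vector for $J$. For $v\in\Lambda$ with weights $\beta,\gamma,\lambda$ we compute
$$\langle\zeta,v\rangle=(\rho,\beta+\gamma+\lambda)-(\rho,\beta)-(\rho_J,\gamma)-(\rho,\lambda)=0.$$
So $X^\zeta$ is central. Two terms of its minimal equation must have the same leading exponent. Dividing their coefficients gives an element
$$C=\varphi(b')\varphi(b)^{-1}\in Z(\mathcal F_0)\qquad(b,b'\in\mathbf U^\imath)$$
with leading exponent $p\zeta$ for some integer $p\ne0$.

### A finite-dimensional module

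Adjoin to $\mathcal T(\widehat\Lambda)$ an invertible element $Y$ with $YX^uY^{-1}=q^{(2\rho,\lambda(u))}X^u$. Omitting $\varphi$ from the notation, set
$$v\circ K_i=K_i^{-1}vK_i,\qquad v\circ K_i'=K_i'^{-1}vK_i',$$
$$v\circ E_i=K_i^{-1}[v,E_i],\qquad v\circ F_i=vF_i-F_i\,(v\circ K_i').$$
This is a right action of $\mathbf U$ on $\mathcal T(\widehat\Lambda)[Y^{\pm1}]$. Indeed, let $\mathsf S$ be the antipode. The powers of $s$ cancel when $(\psi\mathsf S\otimes\psi)\Delta$ is applied to a generator of $\mathbf U$, so the right adjoint action specialises at $s=0$.

Specialising the identity $1\otimes x=\sum x_{(1)}\mathsf S(x_{(2)})\otimes x_{(3)}$ in the same way gives
$$v\,\varphi(x)=\sum\varphi(x_{(1)})\,(v\circ x_{(2)})\qquad(x\in\mathbf U^\imath).\tag{6.1}$$
Here $x_{(1)}\in\mathbf U^\imath$ by the coideal property.

We have $Y\circ E_i=0$, $Y\circ K_i=Y$ and $Y\circ K_i'=q_i^2Y$. For a homogeneous polynomial $y$ in the $f_l$, (4.5) gives
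$$(yY)\circ F_i=\bigl(yf_i-q_i^2q^{(\alpha_i,|y|)}f_iy\bigr)Y.$$
Thus $Y\circ F_i=(1-q_i^2)f_iY$ and $Y\circ F_i^2=0$.

So $V=Y\circ\mathbf U$ is a graded quotient of $\mathbf U^-/\sum_iF_i^2\mathbf U^-$. The latter has the graded dimension of the simple module of highest weight $\rho$. Choose a homogeneous basis $v_r=y_rY$ of $V$ with $y_1=1$. It is finite, each $y_r$ lies in $\mathcal T(\Lambda_{\mathbf a})$, and
$$(\rho,\,|y_r|+2\rho)=0\quad\text{for at most one }r.\tag{6.2}$$

### A linear system

By (6.1), $v_r\varphi(x)=\sum_s\pi(x)_{rs}v_s$, where $\pi$ is the homomorphism $(\varphi\otimes\text{action on }V)\Delta$. Its entries lie in $\varphi(\mathbf U^\imath)$.

By the choice of $M$, the top $\eta$-components of $\pi(B_i)$, $\pi(E_j)$ and $\pi(k)$ are the diagonal matrices $f_i\otimes K_i'$, $e_j'\otimes1$ and $\varphi(k)\otimes k$. Define a character $\chi_r$ of $\Lambda$ using (4.4):

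* for $u\in\Lambda_{\mathbf a}$, it is the eigenvalue of $K'_{\beta(u)}$ on $v_r$;
* on $\Lambda_{\mathbf b}$, it is trivial;
* on $\Lambda_0\cong\Gamma$, it is the eigenvalue on $v_r$.

Let $x\ne0$, and let $g$ be the leading exponent of $\varphi(x)$. Expand $x$ in the basis (F5) and use the independence of (4.6). This shows that the off-diagonal entries of $\pi(x)$ have $\eta$-degree less than $\eta(g)$. It also shows that the leading term of $\pi(x)_{rr}$ is $\chi_r(g)$ times that of $\varphi(x)$.

The element $C^Y=YCY^{-1}$ is central in $\mathcal F$. It has the same leading term as $C$, because $\lambda(\zeta)=0$. From $v_r\varphi(b')=C^Yv_r\varphi(b)$ we obtain
$$\sum_sA_{rs}\,y_s=0,\qquad A=\pi(b')-C^Y\pi(b).$$
The entries of $A$ lie in $\mathcal F'$. Its off-diagonal entries have smaller $\eta$-degree than $\varphi(b')$. The entry $A_{rr}$ has the same $\eta$-degree as $\varphi(b')$ whenever $\chi_r(\zeta)^p\ne1$. Since
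$$\chi_r(\zeta)=q^{(2\rho,\,|y_r|+2\rho)},$$
(6.2) shows that this fails for at most one $r$.

Deleting that row and column leaves a matrix whose diagonal strictly dominates in $\eta$-degree, and such a matrix is invertible. So the right vector space of solutions is one-dimensional, and it is spanned by a vector over $\mathcal F'$. As $y_1=1$, all $y_s$ lie in $\mathcal F'$. In particular $f_i\in\mathcal F'$.

Proposition 2(d) now gives $\mathcal T(\Lambda_{\mathbf a})\subset\mathcal F'$. Also $\mathcal T(\Lambda_0)\subset\mathcal F'$. For $j\in J$ we have $e_j\in\mathcal T(\Lambda_{\mathbf a}\oplus\Lambda_0)$, so $e_j'=\varphi(E_j)-e_j\in\mathcal F'$. Applying Proposition 2(d) again gives $\mathcal T(\Lambda_{\mathbf b})\subset\mathcal F'$. By (4.4), $\mathcal F'=\mathcal F$. **This proves Theorem B(1).**

## 7. The image and the Weyl group

### Two valuations

Fix a row $R$ and put $\mathcal F_R=\operatorname{Frac}\mathcal K_R$. Choose any base point of $R$ and rotate the labels so that it is $0$. Call a real linear form $\nu$ on $\Lambda$ *adapted* if $\nu(\varepsilon_s)=\delta_{s,0}$ for $s\in R$. Put
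$$\nu'=\nu-c_0\quad(h=1),\qquad\nu'=\nu-c_0-c_{-1}\quad(h=2).$$
By (5.1), $\nu'(\varepsilon_s)=-\delta_{s,\,1-2h}$.

For any linear form $\nu$, let $\nu(f)$ be its minimum on the exponents of $f$. This extends to a valuation on $\mathcal F$.

**Lemma 7.** *The valuations $\nu$ and $\nu'$ agree on $\mathcal F_R$.*

*Proof.* On a block, $\nu$ is minimal at the first exponent and $\nu'$ is minimal at the last, and the two minima are equal. So $P_g$ has a unique top exponent $g^{\rm top}$, and
$$\nu(P_g)=\nu(g)=\nu'(g^{\rm top})=\nu'(P_g).$$
The map $g\mapsto g^{\rm top}$ is injective, because $c_R(g^{\rm top})$ is a cyclic shift of $-c_R(g)$, and $c_R(g)$ determines $g^{\rm top}-g$.

In a nonzero combination of the $P_g$, consider the indices with least $\nu(g)$. A minimal such $g$ survives as an exponent, and so does a maximal such $g^{\rm top}$. Thus $\nu=\nu'$ on $\mathcal K_R$ by Lemma 4, and hence on $\mathcal F_R$. ∎

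From now on, coordinates refer to the basis of the seed. Passing to the lowest part of $f$ for a linear form that vanishes on $\varepsilon_k$ preserves $(L_k)$.

**Lemma 8.** *Suppose that $k^+\ne k$, that $f$ satisfies $(L_k)$, and that $c_{k^+}\le t$ on all exponents of $f$. Then $c_k\le t$ on the part of $f$ with lowest $\varepsilon_k$-coordinate.*

*Proof.* Let $u$ be an exponent of that part. If $n_k(u)\le0$, use (4.2). Otherwise $(L_k)$ provides an exponent $u+p\varepsilon_k$ with $p\ge n_k(u)$. Since $c_{k^+}(\varepsilon_k)=1$, we get $c_k(u)\le c_{k^+}(u)+p\le t$. ∎

**Lemma 9.** *Let $f\ne0$ satisfy $(L_s)$ for all $s\in R$. Let $\nu$ be adapted, with $\nu'(f)>\nu(f)-h$. Take the $\nu$-lowest part of $f$, and then successively the lowest parts for the coordinates of $\varepsilon_{-h},\varepsilon_{-2h},\dots,\varepsilon_{-(n-1)h}$. All remaining exponents are $R$-negative.*

*Proof.* By Lemma 8 it suffices to show that $c_0\le0$ on the $\nu$-lowest part. If $h=1$, then on that part $c_0\le\nu(f)-\nu'(f)<1$.

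Let $h=2$. The form $\nu_1=\nu-c_0$ vanishes on $\varepsilon_0,\varepsilon_2,\dots,\varepsilon_{n-3}$. On the $\nu_1$-lowest part of $f$ we have
$$c_0\ge\nu(f)-\nu_1(f),\qquad c_{n-1}\le\nu_1(f)-\nu'(f).$$
Applying Lemma 8 to that part at $n-3,\dots,2,0$ gives $\nu(f)-\nu_1(f)\le\nu_1(f)-\nu'(f)$. So on the $\nu$-lowest part,
$$c_0\le\nu(f)-\nu_1(f)\le\tfrac12\bigl(\nu(f)-\nu'(f)\bigr)<1.\qquad∎$$

### The image

**Proposition 10.** *$\varphi(\mathbf U^\imath)=\mathcal L\cap\bigcap_R\mathcal F_R$.*

*Proof.* The inclusion $\subset$ was proved in §5. Call a vector *negative* if all its charges are $\le0$. Let $\mathrm{pr}$ be the projection of $\mathcal T$ onto the span of the negative monomials. It suffices to show that $\mathrm{pr}$ is injective on the right-hand side and surjective on the left-hand side.

*Injectivity.* Order the basis of $\Lambda$ with the frozen vectors first and then the rows, each row in the order $\varepsilon_0,\varepsilon_{-h},\varepsilon_{-2h},\dots$. Let $g$ be the lexicographically least exponent of a nonzero element $f$ of the right-hand side.

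Given $R$, let $\nu$ be the $\varepsilon_0$-coordinate plus large multiples of the earlier coordinates. Choose the multiples so that minimising $\nu$ on $f$ minimises these coordinates lexicographically. This $\nu$ is adapted, so Lemmas 7 and 9 show that $g$ is $R$-negative. This holds for every $R$, so $\mathrm{pr}f\ne0$.

*Surjectivity.* Let $\mathcal A\cong\mathbf U^-$ be the algebra generated by the $f_i$. Its elements have two properties.

* They satisfy $(L_k)$ whenever $k<k^+$ both lie in $\mathbf a$. Indeed, $f_i$ is an $\eta$-component of $\varphi(B_i)$, and $\eta(\varepsilon_k)=0$.
* Their exponents have $c_k\le0$ at the last position of each colour in $\mathbf a$. This is Lemma 5(a), applied to $f_i$ for colours other than $i^*$, and to $f_i-X^{(\alpha_{i^*},-\xi_{k_1},0)}$ for the colour $i^*$.

Lemma 8 now shows that $\mathrm{pr}$ is injective on $\mathcal A$.

By (3.2), the negative vectors of $\Lambda_{\mathbf a}$ with a given $\beta$ correspond to the partitions of $\beta$ into positive roots. Their number is $\dim\mathbf U^-_{-\beta}$. So $\mathrm{pr}$ maps $\mathcal A$ onto the span of the negative monomials of $\Lambda_{\mathbf a}$. The same argument applies to the $e_j'$ and $\Lambda_{\mathbf b}$.

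By (4.4) and (4.6), for every negative $g\in\Lambda$ there is $x\in\mathbf U^\imath$ with
$$\mathrm{pr}\,\varphi(x)=X^g+\text{terms of lower }\eta\text{-degree}.$$
Since $\eta\ge0$ on negative vectors, induction on $\eta$ finishes the proof. ∎

### The reflections

Let $\alpha_R$ be the sum of the simple roots whose colours occur in $R$. The sum $\varepsilon_R=\sum_{s\in R}\varepsilon_s$ telescopes to $(-\alpha_R,0,0,0,\alpha_R)$. By (4.2), the monomial $t_R=X^{h\varepsilon_R}$ is central. All its $R$-charges equal $2$.

**Lemma 11.** *If $c_R(u)=(-1,\dots,-1)$, then $X^u(1+t_R)\in\mathcal K_R$.*

*Proof.* Subtract from $P_u$ multiples of the $P_g$ with $g$ above $u$, to obtain the unique $y\in\mathcal K_R$ whose only $R$-negative term is $X^u$. Then $f=y-X^u$ satisfies $(L_s)$ for $s\in R$ and has no $R$-negative exponent.

The top exponent $u+h\varepsilon_R$ of $P_u$ occurs in none of the subtracted $P_g$. Indeed, for a suitable base point,
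$$\nu'(P_g)=\nu(g)>\nu(u)=\nu'(u+h\varepsilon_R).$$
So its coefficient in $y$ is a power of $q^{1/2}$. The anti-automorphism that fixes all $X^v$ and inverts $q^{1/2}$ preserves $\mathcal K_R$, so it fixes $y$ by uniqueness. Hence that coefficient is $1$.

Now take any base point and any adapted $\nu$. Lemma 7 gives $\nu'(y)=\nu(u)$, while $\nu'(u)=\nu(u)+h$. So $\nu'(f)\ge\nu(u)$. Lemma 9 then forces $\nu(f)\ge\nu(u)+h$.

For an exponent $u+\sum a_s\varepsilon_s$ of $f$, these two inequalities say that $a_{1-2h}\le h$ and $a_0\ge h$. Varying the base point shows that all $a_s=h$. Thus $f=X^ut_R$. ∎

*Proof of Theorem B(2) and (3).* Take $u$ as in Lemma 11 and put $t=t_R$. Both $X^u(1+t)$ and $X^{2u}t$ lie in $\mathcal K_R$. Hence $t+t^{-1}\in\mathcal F_R$ and $X^u\in\mathcal F_R(t)$.

By (4.2), a central monomial has constant charge on $R$. Up to a scalar it is a power of $X^u$ times a monomial with $c_R=0$, so it lies in $\mathcal F_R(t)$. Theorem B(1) therefore gives $\mathcal F=\mathcal F_R(t)$. Moreover $t\notin\mathcal F_R$ by Lemma 7, since $\nu(t)=h$ and $\nu'(t)=-h$.

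So $\mathcal F=\mathcal F_R\oplus\mathcal F_Rt$, and $t\mapsto t^{-1}$ defines an automorphism $r_R$ of $\mathcal F$ with fixed skew field $\mathcal F_R$. It sends $X^u$ to $X^ut$. Consequently, if $v$ has constant charge $c$ on $R$, then
$$r_R(X^v)=X^{v-ch\varepsilon_R}.\tag{7.1}$$

Let $G$ be the group generated by the $r_R$. It fixes $\mathcal F_0$ and permutes the central monomials. By Theorem B(1) it acts faithfully on them. Over $\mathbb Q$, the radical of $\Lambda$ is the direct sum of its zero-charge part and the space of vectors $(-\mu,0,0,0,\mu)$ with $\sigma\mu=\mu$. By (7.1), $r_R$ fixes the first summand and acts on the second by
$$\mu\longmapsto\mu-h\,(\alpha_j^\vee,\mu)\,\alpha_R\qquad(j\text{ a colour of }R).$$
This is the action of the longest element of the parabolic subgroup for the colours of $R$. These longest elements generate $W^\sigma$, which acts faithfully on the $\sigma$-fixed weights. Hence $G\cong W^\sigma$.

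Since $\mathcal F^G=\bigcap_R\mathcal F_R$, Proposition 10 says that $\varphi(\mathbf U^\imath)=\mathcal L\cap\mathcal F^G$. In particular $Z(\mathcal T)^G\subset\varphi(\mathbf U^\imath)$, and so $Z(\mathcal F)^G=Z(\mathcal F_0)$. The tensor decomposition in Theorem B(1) now gives $\mathcal F^G=\mathcal F_0$.

Finally, an element of $\mathcal W$ is determined by its restriction to $Z(\mathcal F)$, and that restriction lies in $\operatorname{Gal}(Z(\mathcal F)/Z(\mathcal F_0))=G$. So $\mathcal W=G$. ∎

Together with Lemma 1, this also identifies the centre of $\mathbf U^\imath$ with $Z(\mathcal T)^{\mathcal W}$. Compare the description of the centre by Kolb and Letzter [KL].
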